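\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfh}{\mathfrak{h}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\chara}{char}

\begin{document}
\title{Bounded representation growth in every characteristic}
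\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected semisimple group over a non-Archimedean local field $F$. We show that the degree of representation growth of a compact open subgroup of $G(F)$ is at most $40$, and at most $2$ if $\chara F\neq2,3$. This proves the boundedness conjecture of Larsen and Lubotzky in all characteristics. We obtain similar bounds for arithmetic groups with the congruence subgroup property over any global function field. We also show that the group of points of a simply connected simple Chevalley group over any compact discrete valuation ring has at most $Cd^{22}$ irreducible representations of dimension at most $d$, with $C$ an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-Archimedean local field whose ring of integers $\cO$ has residue field $\F_q$ of characteristic $p$. For a profinite group $K$, let $R_d(K)$ be the number of continuous irreducible complex representations of $K$ of dimension at most $d$, up to isomorphism. The degree of representation growth of $K$ is
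\[
\alpha(K)=\limsup_{d\to\infty}\frac{\log R_d(K)}{\log d}.
\]

Let $K$ be a compact open subgroup of $G(F)$, where $G$ is simply connected and semisimple. Larsen and Lubotzky \cite[Section~11]{LL} conjectured that $\alpha(K)$ has an upper bound independent of $G$. Aizenbud and Avni \cite{AA1} proved this when $\chara F$ is zero or sufficiently large in terms of $G$, by relating $\alpha(K)$ to the singularities of representation varieties of surface groups. In characteristic zero the bound was lowered to $2$ by Budur \cite{Budur} for $\SL_n$ and by Herbig, Schwarz and Seaton \cite{HSS} in general. The corresponding results for arithmetic groups \cite{AA2,Budur} also exclude a finite set of characteristics which depends on $G$.

In a fixed positive characteristic neither the orbit method nor resolution of singularities is available, and much less is known. Lubotzky and Martin \cite{LM} showed that $\alpha(K)$ is finite for odd $p$. The value of $\alpha(\SL_n(\cO))$ is known for $n=2$, $p>2$ \cite{Jaikin} and for $n=3$, $p>3$ \cite{OPS}, and there are bounds for $n=p=2$ \cite{HaSt}. One would like to transfer results from characteristic zero by comparing $G(\F_q[t]/t^r)$ with $G(W_r(\F_q))$, where $W_r$ denotes Witt vectors of length $r$. These groups have the same character degrees if $r=2$ and $G=\SL_n$, by a theorem of Stasinski \cite{Sta} completing work of Singla. The same holds if $r=2$ and $p$ is very good \cite{SVG}, or if $p$ is large in terms of $G$ and $r$ \cite{Hadas}, but it fails in general \cite{HaSi}. As far as we know, for no prime $p$ was $\alpha(\SL_n(\F_p[[t]]))$ known to be bounded as $n\to\infty$.

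In this paper we prove the conjecture with no restriction on the characteristic. Theorem~\ref{thm:main} states that for all $F$, $G$ and $K$ as above,
\[
\alpha(K)\leq40,\qquad\text{and}\qquad\alpha(K)\leq2\quad\text{if }\chara F\neq2,3.
\]
In characteristic $3$ only factors of type $G_2$ need to be excluded from the second bound. The assumption that $G$ is simply connected cannot be dropped, since $\PGL_p(\F_p[[t]])$ has infinitely many characters of degree one.

The proof rests on an inequality for finite groups, Proposition~\ref{prop:descent}. We apply it to the Heisenberg subgroup $U$ attached to the highest root and to a smaller semisimple group $H$ which normalises $U$ and fixes the highest root subgroup. A representation of level $r$ is detected by this root subgroup, so its dimension is at least a large power of $q^r$ times that of a projective representation of a subgroup of $H(\cO)$. The fourth power of this factor makes up for the index of $H$ in $G$ at level $r$, which allows an induction on $\dim G$.

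Heisenberg subgroups were used to bound degrees from below by Landazuri and Seitz \cite{LaSe}, and over local rings in \cite{BKMS}. Towers of them underlie Salmasian's extension \cite{Sal} of Howe's notion of rank. Here they are used to bound the number of representations. The cocycles which arise are handled by the twisted Frobenius formula (see \cite{Turaev}), so that we never have to extend a character.

For unramified groups the argument is uniform in all parameters. Theorem~\ref{thm:unramified} gives an absolute constant $C$ such that
\[
R_d(G(\cO))\leq Cd^{22}
\]
for all $d$, all $\cO$ and all simply connected simple Chevalley groups $G$. This is an analogue for local rings of bounds of Liebeck and Shalev \cite{LiSh} for finite fields. In Section~\ref{sec:global} we deduce bounds for arithmetic groups over arbitrary global function fields, and show that the jet schemes of representation varieties of surface groups of genus at least $12$ are irreducible in every positive characteristic. We do not determine the exact value of $\alpha(K)$, and we have not tried to optimise the numbers $22$ and $40$.

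\section{Notation and preliminaries}\label{sec:prelim}

Let $\varpi$ be a prime element of $\cO$, put $\cO_r=\cO/\varpi^r\cO$ and normalise $|\varpi|=q^{-1}$. Fix a non-trivial additive character $\psi$ of $F$. For a finite or profinite group $\Gamma$, put
\[
\zeta_\Gamma(s)=\sum_{\tau\in\Irr(\Gamma)}(\dim\tau)^{-s}.
\]
If $\Gamma$ is infinite, $\alpha(\Gamma)$ is the abscissa of convergence of this series. Let $\Gamma'$ be an open subgroup of index $e$. If $\sigma\in\Irr(\Gamma')$ lies under $\tau\in\Irr(\Gamma)$, then $\dim\sigma\leq\dim\tau\leq e\dim\sigma$, and each of $\sigma,\tau$ leaves at most $e$ possibilities for the other. Hence, for $s\geq0$,
\begin{equation}\label{eq:index}
\zeta_\Gamma(s)\leq e\,\zeta_{\Gamma'}(s),\qquad\zeta_{\Gamma'}(s)\leq e^{1+s}\zeta_\Gamma(s).
\end{equation}
In particular, $\alpha$ is a commensurability invariant.

We also use the following standard fact. Suppose that $Z$ is a central subgroup of $U$ containing $[U,U]$, and that $\theta\in\Irr(U)$ lies over $\chi\in\Irr(Z)$. Then
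\begin{equation}\label{eq:heis}
\theta(1)^2=[U:R_\chi],\qquad\text{where }R_\chi=\{u\in U\mid\chi([u,U])=1\}.
\end{equation}

Let $G$ be a simply connected, absolutely almost simple group over a field, with absolute rank $\ell$ and dual Coxeter number $h$. We regard $A_1=C_1$ and $B_2=C_2$ as being of type $C$, so ``type $A$'' means $A_\ell$ with $\ell\geq2$. We call the prime $2$ \emph{special} for every $G$, and the prime $3$ special if $G$ has type $G_2$. No other characteristic is special.

Let $\beta$ be the highest root. The coroot $\beta^\vee$ gives a grading $\Lie(G)=\bigoplus_{i=-2}^2\mfg_i$ with $\dim\mfg_2=1$ and $\dim\mfg_1=2h-4$. The derived group of the centraliser of $\beta^\vee$ is simply connected. Its codimension in $G$ is $4h-4$ in type $A$ and $4h-5$ otherwise. It has at most three absolutely simple factors, at most one of rank greater than one, and none of type $G_2$. In the weight lattice $\beta$ is indivisible, except in type $C$, where it is twice a fundamental weight.

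The bracket $\mfg_1\times\mfg_1\to\mfg_2$ pairs the root $\gamma$ with $\beta-\gamma$. The structure constant is $\pm1$ if $\gamma$ is long, and $\pm2$ (in type $G_2$, $\pm3$) if $\gamma$ is short. Let $2a$ be the rank of this pairing. Then $a+1=h-1$, except for type $C$ in characteristic $2$ and the following cases:
\begin{equation}\label{eq:table}
\begin{array}{c|ccc}
\text{type, characteristic}&B_n,\ 2&F_4,\ 2&G_2,\ 3\\\hline
a+1&2n-3&5&2\\
4h-5&8n-9&31&11
\end{array}
\end{equation}
Thus, apart from type $C$ in characteristic $2$, we have $a+1\geq\ell$, and the codimension above is at most $7(a+1)$.

\begin{lem}\label{lem:span}
Let $G$ be as above, over a field $k$. Assume that $G$ is split, or that $k$ is finite of order larger than a certain number $q_0(\ell)$. Then $\Lie(G)$ is spanned by the $G(k)$-conjugates of a highest root vector $e_\beta$.
\end{lem}

\begin{proof}
Assume that $G$ is split, and let $\mathfrak m$ be the span. Using the Weyl group, we see that $\mathfrak m$ contains all long root vectors. If there are two root lengths, take adjacent simple roots $\gamma$ (long) and $\delta$ (short). Outside type $G_2$ we have
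\[
\Ad(x_\delta(1))e_\gamma=e_\gamma\pm e_{\gamma+\delta}\pm e_{\gamma+2\delta},
\]
with $\gamma+2\delta$ long, so $e_{\gamma+\delta}\in\mathfrak m$. In type $G_2$ the same computation gives $e_{\gamma+\delta}\pm e_{\gamma+2\delta}\in\mathfrak m$, and applying $\Ad(x_{-\gamma}(1))-1$ gives $e_\delta\in\mathfrak m$. Thus $\mathfrak m$ contains all root vectors. Since $\Ad(x_\gamma(1))e_{-\gamma}=e_{-\gamma}+h_\gamma-e_\gamma$ for every root $\gamma$, it contains all the $h_\gamma$. These span the Lie algebra of the torus because $G$ is simply connected.

Now let $k$ be finite, so that $G$ is quasi-split, and let $N$ be the unipotent radical of the opposite Borel subgroup. By the split case and the density of the big cell, $\Ad(N(\bar k))e_\beta$ spans $\Lie(G)\otimes\bar k$. So, for a non-zero linear form $\xi$ on $\Lie(G)$, the equation $\xi(\Ad(u)e_\beta)=0$ defines a proper hyperplane section of $N\subset\End(\Lie G)$. Its degree is bounded in terms of $\ell$, so it has $O_\ell(|k|^{\dim N-1})$ rational points. For large $k$ this is less than $|N(k)|=|k|^{\dim N}$.
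\end{proof}

We may assume that $q_0(\ell)$ increases with $\ell$.

\section{Descent for finite groups}\label{sec:descent}

This section is devoted to the following inequality, from which all our bounds are derived.

\begin{prop}\label{prop:descent}
Let $Y\leq Z\leq U$ and $H$ be subgroups of a finite group $\Gamma$, such that $H$ normalises $U$ and $Z$ is central in $UH$. Let $\Delta$ be a normal subgroup of $\Gamma$, and let $N,M>0$. Assume that:
\begin{enumerate}
\item $\Delta$ lies in a subgroup generated by $N$ conjugates of $Y$;
\item if $\chi\in\Irr(Z)$ is non-trivial on $Y$ and $\theta\in\Irr(U)$ lies over $\chi$, then $\theta(1)\,o(\chi)\geq M$, where $o(\chi)$ is the size of the orbit of $\chi$ under the normaliser of $Z$ in $\Gamma$.
\end{enumerate}
Let $\mathcal T$ be the set of $\tau\in\Irr(\Gamma)$ which are non-trivial on $\Delta$. Then $\dim\tau\geq M$ for all $\tau\in\mathcal T$, and for every even integer $s\geq0$,
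\[
\sum_{\tau\in\mathcal T}(\dim\tau)^{-s}\leq N\,|U\cap H|\,[\Gamma:H]\,M^{-s-2}\,\zeta_H(s).
\]
\end{prop}

The restriction to even $s$ comes from the next lemma.

\begin{lem}\label{lem:projective}
Let $H$ be a finite group and $s\geq0$ an even integer. If $\sigma$ runs through the irreducible projective representations of $H$ with a fixed cocycle, then $\sum_\sigma(\dim\sigma)^{-s}\leq\zeta_H(s)$.
\end{lem}

\begin{proof}
Write $s=2g-2$. The $\sigma$ correspond to the irreducible representations of a central extension $\tilde H$ of $H$ by a finite cyclic group $A$ which lie over a fixed $\nu\in\Irr(A)$. For $c\in A$, let $n(c)$ be the number of solutions of $[x_1,y_1]\cdots[x_g,y_g]=c$ in $\tilde H$. The Frobenius formula gives
\[
\sum_{c\in A}\nu(c)n(c)=|A|\,|\tilde H|^{2g-1}\sum_{\sigma\in\Irr(\tilde H\mid\nu)}(\dim\sigma)^{2-2g}.
\]
Since $n(c)\geq0$, the left-hand side is largest when $\nu=1$.
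\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:descent}]
Let $\mathcal R$ be the set of $\rho\in\Irr(UH)$ which are non-trivial on $Y$. For each $\rho\in\mathcal R$ choose $\theta_\rho\in\Irr(U)$ under it, and put $m_\rho=\dim\rho/\theta_\rho(1)$. Write $\langle\tau,\rho\rangle$ for the multiplicity of $\rho$ in the restriction of $\tau\in\Irr(\Gamma)$.

Suppose that $\langle\tau,\rho\rangle\neq0$, and let $\chi$ be the character by which $Z$ acts in $\rho$. Each conjugate of $\chi$ has an eigenspace of dimension at least $\dim\rho$ in $\tau$. Thus
\begin{equation}\label{eq:lower}
\dim\tau\geq o(\chi)\dim\rho\geq Mm_\rho.
\end{equation}

A representation $\tau\in\mathcal T$ has no non-zero $\Delta$-fixed vector. By (1), some $N$ translates of its space of $Y$-fixed vectors intersect in zero, so this space has codimension at least $\dim\tau/N$. In other words,
\[
\dim\tau\leq N\sum_{\rho\in\mathcal R}\langle\tau,\rho\rangle\dim\rho.
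\]
In particular, $\dim\tau\geq M$. Using \eqref{eq:lower} and the identity $\sum_{\tau\in\Irr(\Gamma)}\langle\tau,\rho\rangle\dim\tau=[\Gamma:UH]\dim\rho$, we obtain
\begin{align*}
\sum_{\tau\in\mathcal T}(\dim\tau)^{-s}
&\leq N\sum_{\rho\in\mathcal R}\dim\rho\sum_\tau\langle\tau,\rho\rangle\dim\tau\cdot(\dim\tau)^{-s-2}\\
&\leq N\,[\Gamma:UH]\,M^{-s-2}\sum_{\rho\in\mathcal R}\theta_\rho(1)^2m_\rho^{-s}.
\end{align*}

We can only enlarge the last sum by letting $\rho$ run through all irreducible representations of $U\rtimes H$. Consider those lying over a given $\theta\in\Irr(U)$, whose stabiliser $H_\theta$ has index $e$ in $H$. By Clifford theory \cite[Chapters 6 and 11]{Isaacs}, they correspond to the irreducible projective representations $\sigma$ of $H_\theta$ with a certain cocycle, and $m_\rho=e\dim\sigma$. By Lemma~\ref{lem:projective} and \eqref{eq:index}, they contribute at most
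\[
\theta(1)^2e^{-s}\zeta_{H_\theta}(s)\leq e\,\theta(1)^2\zeta_H(s).
\]
Summing over the $H$-orbits on $\Irr(U)$ gives $|U|\,\zeta_H(s)$. Finally, $[\Gamma:UH]\,|U|=[\Gamma:H]\,|U\cap H|$.
\end{proof}

\section{Unramified groups}\label{sec:unramified}

In this section $G$ is a simply connected semisimple group scheme over $\cO$ with absolutely almost simple fibres of absolute rank $\ell$. Such a group is quasi-split. We call $G$ \emph{admissible} if it is split or if $q>q_0(\ell)$. The \emph{level} of $\tau\in\Irr(G(\cO))$ is the least $r\geq0$ such that $\tau$ factors through $G(\cO_r)$.

We attach to $G$ a subgroup scheme $H$, of codimension $\kappa$, and a number $\mu$, as follows.
\begin{enumerate}
\item[(I)] If $p$ is odd or $G$ is not of type $C$, let $H$ be the derived group of the centraliser of $\beta^\vee$. Put $\mu=a+1$, with $a$ computed in characteristic $p$.
\item[(II)] If $p=2$ and $G=\SL_2$, let $H=1$ and $\mu=1/2$. Here $\kappa=3$.
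\item[(III)] If $p=2$ and $G=\Sp_{2n}$ with $n\geq2$, let $H=\Sp_{2n-4}$ and $\mu=(n-1)/2$. Here $\kappa=8n-6$.
\end{enumerate}
If $G$ is admissible, then $H$ is a product of Weil restrictions of admissible groups over unramified extensions of $\cO$, and its absolute rank is less than $\ell$.

\begin{prop}\label{prop:unramified}
Let $G$ be admissible and $r\geq2$. Every $\tau\in\Irr(G(\cO))$ of level $r$ has dimension at least $q^{\mu r}/4$. For every even $s\geq0$ there is a constant $C_s$, depending only on $s$, such that
\[
\sum_{\tau\text{ of level }r}(\dim\tau)^{-s}\leq C_s\,\ell^2\,q^{(\kappa-(s+2)\mu)r}\,\zeta_{H(\cO_r)}(s).
\]
\end{prop}

\begin{proof}
We apply Proposition~\ref{prop:descent} to $\Gamma=G(\cO_r)$, its subgroup $H(\cO_r)$, and the kernel $\Delta\cong\Lie(G)(\F_q)$ of the map to $G(\cO_{r-1})$. By the order formulae for finite groups of Lie type, $[\Gamma:H(\cO_r)]$ is at most an absolute constant times $q^{\kappa r}$. As $\dim G\leq4\ell^2$, it is enough to find $Y,Z,U$ with $U\cap H(\cO_r)=1$ for which we can take $N=3\dim G$ and $M=q^{\mu r}/4$.

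In cases (I) and (II), let $U$ and $Z\cong\cO_r$ be the groups of $\cO_r$-points of the unipotent subgroups with Lie algebras $\mfg_1\oplus\mfg_2$ and $\mfg_2$. Let $Y=\varpi^{r-1}Z$. Condition (1) holds by Lemma~\ref{lem:span}. Let $\chi\in\Irr(Z)$ be non-trivial on $Y$, so that its stabiliser in $\cO_r^\times$ is trivial.

In case (I), the commutator form on $U/Z$ has rank $2a$ modulo $\varpi$, so \eqref{eq:heis} gives $\theta(1)\geq q^{ar}$. The maximal torus $T$ acts on $Z$ through $\beta\colon T(\cO)\to\cO^\times$. Outside type $C$, the kernel of $\beta$ on $T$ is a torus, so this map is surjective by Lang's theorem and Hensel's lemma. In type $C$, where $p$ is odd, its image has index two. Hence $o(\chi)\geq q^r/4$.

In case (II), $o(\chi)$ is at least the number of squares in $\cO_r^\times$. If $x^2=1$ in $\cO_r$, then $x\equiv\pm1$ modulo $\varpi^{\lceil r/2\rceil}$. There are thus at most $2q^{r/2}$ such $x$, and $o(\chi)\geq q^{r/2}/4$.

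In case (III), write the roots as $\pm\epsilon_i\pm\epsilon_j$ and $\pm2\epsilon_i$, with $H$ corresponding to the indices $3,\dots,n$. Let $U$ be the group of $\cO_r$-points of the unipotent radical of the parabolic subgroup with Levi factor $\GL_2\times H$. Put
\[
Z=x_{\epsilon_1+\epsilon_2}(\cO_r),\qquad Y=x_{\epsilon_1+\epsilon_2}(\varpi^j\cO_r),\qquad j=\lfloor(r-1)/2\rfloor.
\]
For every short root $\gamma$, the group $x_\gamma(\varpi^j\cO_r)$ is conjugate to $Y$. We have
\begin{equation}\label{eq:commutator}
[x_{\epsilon_1-\epsilon_2}(t),x_{2\epsilon_2}(y)]=x_{\epsilon_1+\epsilon_2}(\pm ty)\,x_{2\epsilon_1}(\pm t^2y).
\end{equation}
Take $y=\varpi^{r-1-2j}$ and $t\in\varpi^j\cO_r$. Since every element of $\F_q$ is a square, $t^2y$ takes every value in $\varpi^{r-1}\cO_r$. So $x_{2\epsilon_1}(\varpi^{r-1}\cO_r)$ lies in a subgroup generated by three conjugates of $Y$, and (1) follows from Lemma~\ref{lem:span}.

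A character $\chi$ of $Z$ which is non-trivial on $Y$ has conductor $r'\geq j+1\geq r/2$. The torus acts on $Z$ through all of $\cO^\times$, so $o(\chi)\geq q^{r'}/2$. The root subgroups of $\epsilon_1-\epsilon_i$ and $\epsilon_2+\epsilon_i$, $3\leq i\leq n$, together with $Z$, form a Heisenberg subgroup of $U$ with unimodular commutator form. Restricting $\theta$ to it gives $\theta(1)\geq q^{(n-2)r'}$. This proves (2).
\end{proof}

\begin{thm}\label{thm:unramified}
Let $G$ be admissible.
\begin{enumerate}
\item There is an absolute constant $C$ such that
\[
\zeta_{G(\cO)}(22)\leq1+Cq^{-\max(2,\ell)}.
\]
In particular, $R_d(G(\cO))\leq(1+C)d^{22}$ for all $d\geq1$.
\item Assume that $p$ is not special for $G$. Put $\delta=0$ in type $A$ and $\delta=1$ otherwise. For each real $s>2$ there is a constant $C(\ell,s)$ such that
\[
\zeta_{G(\cO)}(s)\leq1+C(\ell,s)\bigl(q^{1-s}+q^{-2\delta-2(s-2)(h-1)}\bigr).
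\]
\end{enumerate}
\end{thm}

\begin{proof}
We first treat level one. The group $G(\F_q)$ has at most $27.2\,q^\ell$ conjugacy classes \cite[Theorem~1.1]{FG}. By \cite{LaSe}, its non-trivial irreducible representations have dimension at least $cq^\ell$ for an absolute constant $c>0$; the finitely many exceptional groups only affect $c$. So level one contributes $O_s(q^{-(s-1)\ell})$, which is within both bounds.

(1) Put $\nu=24\mu-\kappa$. In the three cases we have $\nu\geq17\ell$, $\nu=9$ and $\nu=4\ell-6$, respectively. In each case $\ell^2q^{-\nu}$ is at most an absolute constant times $q^{-\max(2,\ell)}$. Summing Proposition~\ref{prop:unramified} over $r$, we find an absolute constant $C'$ with
\begin{equation}\label{eq:recursion}
\zeta_{G(\cO)}(22)\leq1+C'q^{-\max(2,\ell)}\zeta_{H(\cO)}(22).
\end{equation}
Let $z_\ell$ be the supremum of $\zeta_{G(\cO)}(22)$ over all $\cO$ and all admissible $G$ of rank at most $\ell$. By \eqref{eq:recursion}, $z_1$ is finite. For $\ell\geq2$, the description of the factors of $H$ gives $\zeta_{H(\cO)}(22)\leq z_1^2z_{\ell-1}$. Hence every $z_\ell$ is finite, and for large $\ell$ we have $z_\ell\leq\max(z_{\ell-1},1+z_{\ell-1}/2)$. So the sequence $(z_\ell)$ is bounded, and the claim follows from \eqref{eq:recursion}.

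(2) We are in case (I), with $\mu=h-1$ and $\kappa=4\mu-\delta$, and $p$ is not special for any factor of $H$. Proposition~\ref{prop:unramified} with exponent $2$ gives $\zeta_{G(\cO_r)}(2)=O_\ell(r^\ell)$ by induction on $\ell$. It then shows that level $r\geq2$ contributes $O_\ell(r^\ell q^{-\delta r})$ to $\zeta_{G(\cO)}(2)$. By the lower bound on dimensions, its contribution to $\zeta_{G(\cO)}(s)$ is
\[
O_{\ell,s}\bigl(r^\ell q^{-(\delta+(s-2)(h-1))r}\bigr).
\]
Now sum over $r\geq2$.
\end{proof}

\begin{rem}\label{rem:SLn}
For $\SL_n$ and $p=2$, the only loss occurs when the induction ends at $\SL_2$. Case (II) gives $\zeta_{\SL_2(\cO_r)}(2)=O(q^r)$, and case (I) then gives $\zeta_{\SL_n(\cO_r)}(2)=O_n(q^r)$. Hence, for all $\cO$ and all $n\geq3$, we have $\alpha(\SL_n(\cO))\leq2+1/(n-1)$. If $n$ is odd, then $\alpha(\SL_n(\cO))\leq2$.
\end{rem}

\section{Arbitrary forms}\label{sec:forms}

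Now let $G$ be any simply connected, absolutely almost simple group over $F$. Choose a closed embedding $G\subset\GL_t$. For a smooth closed $F$-subgroup $H$ of $G$, put
\[
H_0=H(F)\cap\GL_t(\cO),\qquad H_r=H(F)\cap(1+\varpi^r\M_t(\cO))\quad(r\geq1),
\]
and $\mfh_\cO=\Lie(H)\cap\M_t(\cO)$. For $H=G$ we write $K_r$ for these groups. The \emph{level} of $\tau\in\Irr(K_0)$ is the least $r$ such that $\tau$ is trivial on $K_r$. In this section the constants $c,c'$, and those implied by $\ll$ and $\gg$, may depend on $F$, $G$, the embedding and $s$. We fix a norm $|\cdot|$ on each $F$-vector space that occurs.

We use the following consequences of the implicit function theorem. In any analytic chart at the identity, $H_r$ lies between balls of radii $q^{-r\pm c}$ for large $r$. Thus $q^{r\dim H}\ll[H_0:H_r]\ll q^{r\dim H}$. For $c\leq j\leq r\leq2j-c$, the map $g\mapsto g-1$ induces an $H_0$-equivariant isomorphism
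\begin{equation}\label{eq:layer}
H_j/H_r\cong\varpi^j\mfh_\cO/\varpi^r\mfh_\cO.
\end{equation}

Our aim is the following counterpart of Proposition~\ref{prop:unramified}.

\begin{prop}\label{prop:forms}
For a suitable embedding of $G$, there are a number $\mu>0$ and a proper, simply connected semisimple subgroup $H$ (possibly trivial), of codimension $\kappa$, with the following properties.
\begin{enumerate}
\item Every $\tau\in\Irr(K_0)$ of level $r$ satisfies $\dim\tau\gg q^{\mu r}$.
\item For even $s\geq0$, we have
\[
\sum_{\tau\text{ of level }r}(\dim\tau)^{-s}\ll q^{(\kappa-(s+2)\mu)r}\zeta_{H_0/H_r}(s).
\]
\item We have $\kappa\leq42\mu$, and $\kappa\leq4\mu$ if $\chara F$ is not special for $G$.
\end{enumerate}
\end{prop}

In proving this we may assume that $r$ is large. We rely on the classification of simple groups over local fields, which is valid in all characteristics (see \cite[Table~II]{Tits1}, \cite[Section~4]{Tits2} and \cite{BT}). If $G$ is anisotropic, then $G=\SL_1(D)$ for a central division algebra $D$. If $G$ is isotropic, the tables show that one of the following holds:
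\begin{enumerate}
\item[(a)] The vertices joined to $-\beta$ in the extended Dynkin diagram are circled in the Tits index, so that we may take $\beta^\vee$ to be defined over $F$.
\item[(b)] $G=\SL_k(D)$, where $k\geq2$ and $D$ is a central division algebra of degree $d\geq2$.
\item[(c)] $G$ is the non-split group of type $C_n$, $n\geq2$. This is the unitary group of an $n$-dimensional hermitian space, of Witt index $\lfloor n/2\rfloor$, over the quaternion division algebra.
\end{enumerate}

\subsection{Orbits of characters}

If $\Lambda$ is a compact open subgroup of a finite-dimensional $F$-vector space $W$, then every character of $\Lambda$ is the restriction $\psi_\xi$ of $\psi\circ\xi$ for some $\xi\in W^*$.

\begin{lem}\label{lem:orbit}
Let $L$ be a smooth subgroup of $G$ acting linearly on $W$, such that $L_0$ preserves $\Lambda$. Suppose that $\dim(\Lie(L)\cdot\xi)\geq b$ for all non-zero $\xi\in W^*$. Then the $L_0$-orbit of $\psi_\xi$ has $\gg|\xi|^b$ elements.
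\end{lem}

\begin{proof}
If $g\in L_0$ fixes $\psi_\xi$, then $|g\xi-\xi|\ll1$. Let $\xi_0$ be a multiple of $\xi$ lying in a fixed compact subset $\Omega$ of $W^*\setminus\{0\}$. Then $|g\xi_0-\xi_0|\ll|\xi|^{-1}$. The map $g\mapsto g\xi_0$ has rank at least $b$ at every point. By the implicit function theorem and the compactness of $L_0\times\Omega$, the inverse image in $L_0$ of a ball of radius $\varepsilon$ has Haar measure $\ll\varepsilon^b$, uniformly in $\xi_0$. So the stabiliser of $\psi_\xi$ has measure $\ll|\xi|^{-b}$.
\end{proof}

Let $\lambda$ be an $F$-cocharacter of a connected reductive subgroup of $G$, whose weights on the Lie algebra of this subgroup lie in $\{0,\pm1,\pm2\}$. Denote the weight spaces by $\mfg_i$. Within this subgroup, let $L$ be the centraliser of $\lambda$, and let $U$ and $Z$ be the unipotent subgroups with Lie algebras $\mfg_1\oplus\mfg_2$ and $\mfg_2$. Then $Z\cong\mfg_2$ and $U/Z\cong\mfg_1$ are vector groups on which $L$ acts linearly, and the commutator map is the Lie bracket.

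\begin{lem}\label{lem:heis}
Suppose that, for all non-zero $\xi\in Z(F)^*$, the form $\xi([x,y])$ on $\mfg_1$ has rank at least $2a$, and $\dim(\Lie(L)\cdot\xi)\geq b$. If $\theta\in\Irr(U_0)$ lies over $\psi_\xi\in\Irr(Z_0)$, then $\theta(1)\gg|\xi|^a$, and the $L_0$-orbit of $\psi_\xi$ has $\gg|\xi|^b$ elements.
\end{lem}

\begin{proof}
The image of $U_0$ in $\mfg_1$ is a compact open subgroup. If $x\in\mfg_1$ is the image of an element of the radical $R_{\psi_\xi}$, then the linear form $\xi([x,\cdot\,])$ has norm $\ll1$. By compactness, some minor of order $2a$ of the form $\xi([\cdot\,,\cdot])$ has absolute value $\gg|\xi|^{2a}$. Hence $[U_0:R_{\psi_\xi}]\gg|\xi|^{2a}$, and \eqref{eq:heis} gives the first claim. The second is Lemma~\ref{lem:orbit}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:forms} for isotropic groups}

We choose a cocharacter $\lambda$ of $G$, a subgroup $H\leq L$ which centralises $Z$, and numbers $a,b$ as in Lemma~\ref{lem:heis}. For the moment we exclude type $C$ in characteristic $2$.

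In case (a), take $\lambda=\beta^\vee$ and let $H$ be the derived group of $L$. The number $a$ was computed in Section~\ref{sec:prelim}. As the differential of $\beta$ is non-zero, we can take $b=1$. Thus $\kappa\leq7(a+b)$, and $\kappa\leq4(a+b)$ if $\chara F$ is not special.

In case (b), take $\lambda(t)=\operatorname{diag}(t,1,\dots,1,t^{-1})$ and $H=\SL_{k-2}(D)$, so that $\kappa\leq4(k-1)d^2$. Here $Z=D$, which we identify with its dual by the reduced trace. For $\xi\neq0$, the form $\Trd(\xi(xy'-x'y))$ on pairs $(x,y)$ of a row and a column in $D^{k-2}$ is non-degenerate. So $a=(k-2)d^2$. An element of $\Lie(L)$ with corner entries $X,X'\in D$ sends $\xi$ to $X'\xi-\xi X$. If $k\geq3$, then $X$ and $X'$ are arbitrary, so $b=d^2$. If $k=2$, they satisfy $\Trd(X+X')=0$, so we can always take $b=d^2-1$. Adding $(T,\xi T\xi^{-1})$ to $(X,X')$ does not change the action on $\xi$, and it adds $2\Trd T$ to the trace. So $b=d^2$ is also possible for $k=2$ if $\chara F\neq2$. The same inequalities for $\kappa$ hold as in case (a).

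In case (c), where now $\chara F\neq2$, let $\lambda$ be the cocharacter attached to a hyperbolic plane, and let $H$ be the group of its orthogonal complement $V'$. Then $\kappa=8n-6$, $\mfg_1=V'$, and $Z$ is the space of pure quaternions, again identified with its dual. Up to a non-zero constant, the form attached to $\xi\neq0$ is $\Trd(\xi\langle x,y\rangle)$, where $\langle\cdot\,,\cdot\rangle$ is the hermitian form. It is non-degenerate, so $a=2(n-2)$. The map $X\mapsto X\xi+\xi\bar X$ sends $D$ onto the pure quaternions, so $b=3$. Hence $\kappa\leq4(a+b)$.

Put $\mu=a+b$. In each case $\Lie(Z)$ contains a highest root vector over $\bar F$. Since $K_0$ is Zariski dense in $G$, Lemma~\ref{lem:span} over $\bar F$ shows that $\Lie(G)$ has a basis of $K_0$-conjugates of elements of $\Lie(Z)$. By \eqref{eq:layer} we obtain:
\begin{equation}\label{eq:detect}
\parbox{0.8\textwidth}{modulo $K_r$, the group $K_{r-1}$ lies in a subgroup generated by $\dim G$ conjugates of $Z_{r-c}$.}
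\end{equation}
We apply Proposition~\ref{prop:descent} to $\Gamma=K_0/K_r$ and $\Delta=K_{r-1}/K_r$, with the images of $Z_{r-c}$, $Z_0$, $U_0$ and $H_0$. The images of $U_0$ and $H_0$ have an intersection of bounded order, because multiplication $U\times H\to G$ is a closed immersion. If $\psi_\xi$ is non-trivial on $Z_{r-c}$, then $|\xi|\gg q^r$. By Lemma~\ref{lem:heis} we can therefore take $M\gg q^{\mu r}$. This proves (1), (2) and (3).

It remains to treat type $C_n$ when $\chara F=2$. Let $k\geq1$ be the $F$-rank of $G$. Put $D=F$ if $G$ is split, so that $n=k$. Otherwise let $D$ be the quaternion algebra, so that $n\leq2k+1$. Put $m=\dim_FD$. Among the relative roots are $\pm\epsilon_i\pm\epsilon_j$, with root group $D$, and $\pm2\epsilon_i$, with root group $S=\{y\in D\mid\bar y=y\}$. Let $Z'$ be the root group of $2\epsilon_1$. The argument above shows that \eqref{eq:detect} holds with $Z'$ in place of $Z$.

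If $k=1$, take $U=Z=Z'$ and $H=1$. An element $t$ of the maximal split torus acts on $Z$ by $t^2$. If it fixes $\psi_\xi$, then $|t-1|^2\ll|\xi|^{-1}$. So the orbit of $\psi_\xi$ has $\gg|\xi|^{1/2}$ elements, and Proposition~\ref{prop:descent} gives (1) and (2) with $\mu=1/2$. As $n\leq3$, we have $\kappa\leq21=42\mu$.

If $k\geq2$, let $U$ be the unipotent radical of the stabiliser of the isotropic $D$-plane with weights $\epsilon_1,\epsilon_2$. Its Levi factor has the form $\GL_2(D)\times H$, which defines $H$. Let $Z$ be the root group of $\epsilon_1+\epsilon_2$, which is central in $UH$. Choose the embedding of $G$ so that $K_0$ contains the involution which exchanges the basis vectors of weights $\pm\epsilon_2$. It conjugates $Z$ to the root group of $\epsilon_1-\epsilon_2$.

Formula \eqref{eq:commutator} holds for $t\in F$ and $y\in S$. Let $(y_i)$ be a basis of $S$ such that $x_{2\epsilon_2}(\cO y_i)\subset K_0$, and let $y$ run through the $y_i$ and the $\varpi y_i$. Every element of $\cO$ has the form $t_1^2+\varpi t_2^2$. It follows that $Z'_{r-c}$ lies in a subgroup generated by a bounded number of $K_0$-conjugates of $Z_j$, where $j=\lfloor r/2\rfloor-c'$. By \eqref{eq:detect}, condition (1) of Proposition~\ref{prop:descent} holds with $N$ bounded and $Y$ the image of $Z_j$.

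The group $Z$ is the highest root group of the Levi subgroup $\GL_k(D)$ belonging to the isotropic subspace with weights $\epsilon_1,\epsilon_3,\dots,\epsilon_k,-\epsilon_2$. The Heisenberg subgroup of this $\GL_k(D)$ lies in $U$. As in case (b), Lemma~\ref{lem:heis} applies to it with $a=(k-2)m$ and $b=m$. If $\psi_\xi$ is non-trivial on $Z_j$, then $|\xi|\gg q^{r/2}$. So Proposition~\ref{prop:descent} gives (1) and (2) with $\mu=(k-1)m/2$. In the split case $\kappa=8k-6\leq20\mu$. Otherwise $\kappa=16n-28\leq32k-12\leq26\mu$.\qed

\subsection{Proof of Proposition~\ref{prop:forms} for anisotropic groups}

Let $G=\SL_1(D)$, where $D$ has degree $d\geq2$. Take $H=1$, so that $\kappa=d^2-1$. Since the squares of the dimensions of the representations of level $r$ add up to $\ll q^{\kappa r}$, assertion (2) follows from (1).

Let $\tau$ have level $r$, and restrict it to $K_j/K_r$, where $j=\lceil r/2\rceil+c$. By \eqref{eq:layer}, the characters which occur can be identified with a $K_0$-orbit of characters $\psi_\xi$ of $\mfg_\cO$, where $\xi\in\Lie(G)^*=D/F$ and $|\xi|\gg q^{r/2}$. If such orbits have $\gg|\xi|^b$ elements, then (1) holds with $\mu=b/2$. It therefore suffices to show that we can take $b\geq\kappa/2$ if $\chara F\neq2$, and $b\geq\kappa/6$ in any case.

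Let $z\in D\setminus F$ and $e=[F(z):F]$. The centraliser of $z$ has dimension $d^2/e$. So the map $X\mapsto[X,z]$ from $\Lie(G)$ to $D/F$ has rank at least $d^2(1-1/e)-2$. If $d\geq3$, this is at least $\kappa/6$. If $e\geq3$, it is at least $\kappa/2$. If $e=2$ and $\chara F\neq2$, we may assume that $z^2\in F$. Then $X\mapsto[X,z]$ is bijective on the space of elements which anticommute with $z$. This space has dimension $d^2/2$, lies in $\Lie(G)$ and meets $F$ trivially, so the rank is at least $\kappa/2$. By Lemma~\ref{lem:orbit}, we are done unless $d=\chara F=2$.

In this last case choose distinct separable quadratic subfields $E_1,E_2$ of $D$. The map $D/F\to D/E_1\oplus D/E_2$ is injective. So for $E$ equal to one of them, the image of $\xi$ in $D/E$ has norm $\gg|\xi|$. Conjugation by an element $t\in E$ of norm one acts on the $E$-line $D/E$ as multiplication by $t^2$. If $t\in K_0$ fixes $\psi_\xi$, then $|t-1|^2\ll|\xi|^{-1}$. Hence we can take $b=1/2=\kappa/6$.\qed

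\section{The main result}

\begin{thm}\label{thm:main}
Let $F$ be a non-Archimedean local field, $G$ a simply connected semisimple group over $F$, and $K$ a compact open subgroup of $G(F)$. Then $\alpha(K)\leq40$. Moreover, $\alpha(K)\leq2$ unless $\chara F=2$, or $\chara F=3$ and $G$ has a factor of type $G_2$.
\end{thm}

\begin{proof}
Put $s=40$ in the two excluded cases and $s=2$ otherwise. Define the groups $K_r$ by an embedding of $G$, as in Section~\ref{sec:forms}. We show by induction on $\dim G$, for all local fields of the given characteristic at once, that
\begin{equation}\label{eq:poly}
\zeta_{K_0/K_r}(s)\text{ is bounded by a polynomial in }r.
\end{equation}
The filtrations given by two embeddings agree up to a bounded shift for large $r$. So by \eqref{eq:index}, this property does not depend on the embedding. It is preserved by direct products and by Weil restriction, which only rescales $r$. As $G$ is a product of Weil restrictions of absolutely almost simple groups, we may assume that $G$ is absolutely almost simple.

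Let $H$, $\mu$ and $\kappa$ be as in Proposition~\ref{prop:forms}. Then $\kappa\leq(s+2)\mu$, and by construction $H$ has no factor of type $G_2$. Thus
\[
\zeta_{K_0/K_r}(s)-\zeta_{K_0/K_{r-1}}(s)\ll\zeta_{H_0/H_r}(s),
\]
and the right-hand side is polynomially bounded by induction. This proves \eqref{eq:poly}.

To bound $\alpha(K)$ we may assume that $K=K_0$. Since the zeta function of a direct product is the product of the zeta functions, we may again assume that $G$ is absolutely almost simple. Let $\varepsilon>0$. By Proposition~\ref{prop:forms}(1) and \eqref{eq:poly},
\[
\zeta_{K_0}(s+\varepsilon)\ll\sum_{r\geq0}q^{-\varepsilon\mu r}\zeta_{K_0/K_r}(s)<\infty.\qedhere
\]
\end{proof}

\section{Arithmetic groups and surface groups}\label{sec:global}

Let $k$ be a global function field, $S$ a non-empty finite set of places and $\cO_S$ the ring of $S$-integers. Let $G$ be a simply connected, absolutely almost simple $k$-group, and $\Gamma\leq G(k)$ an infinite subgroup commensurable with $G(\cO_S)$. We write $\alpha(\Gamma)$ for the degree of representation growth of the profinite completion of $\Gamma$, so that representations with finite image are counted. The congruence subgroup property means that the congruence kernel is finite. It holds, for instance, for $\SL_n(\F_q[t])$ with $n\geq3$ \cite{BMS}.

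\begin{thm}\label{thm:global}
If $\Gamma$ has the congruence subgroup property, then $\alpha(\Gamma)\leq40$. If in addition $\chara k$ is not special for $G$, then
\[
\alpha(\Gamma)\leq\begin{cases}2+\dfrac1{2\ell}&\text{if $G$ has type $A_\ell$ with $\ell\geq2$},\\[1ex]2&\text{otherwise.}\end{cases}
\]
\end{thm}

\begin{proof}
By strong approximation and the congruence subgroup property, the profinite completion of $\Gamma$ has an open subgroup isomorphic to a product $\prod_{v\notin S}K_v$. Here $K_v$ is compact and open in $G(k_v)$, and for almost all $v$ it is the group of integral points of an admissible group scheme. Let $q_v$ be the order of the residue field at $v$, and let $s$ exceed the asserted bound.

By Theorem~\ref{thm:main}, each $\zeta_{K_v}(s)$ is finite. By Theorem~\ref{thm:unramified}, there is an $\eta>1$ such that $\zeta_{K_v}(s)=1+O(q_v^{-\eta})$ for almost all $v$. In type $A_\ell$ we use here that $h-1=\ell$. Since $\sum_vq_v^{-\eta}$ converges, so does $\prod_v\zeta_{K_v}(s)$.
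\end{proof}

The bound $2$ is attained in type $A_1$, because $\SL_2(\F_q)$ has about $q$ irreducible representations of dimension about $q$.

Finally, we return to the geometric side of \cite{AA1}. Let $\pi_g$ be the fundamental group of a closed orientable surface of genus $g$. In characteristic zero, a locally complete intersection variety has rational singularities if and only if all its jet schemes are irreducible \cite{Mustata}. The second part of the following corollary is thus a positive characteristic form of the theorem of Aizenbud and Avni on the singularities of $\Hom(\pi_g,G)$.

\begin{cor}
Let $G$ be a simply connected simple Chevalley group of rank $\ell$, and let $g\geq12$.
\begin{enumerate}
\item For all $\cO$, all $r\geq1$ and all $\gamma\in G(\cO_r)$, the number $n(\gamma)$ of solutions of $[x_1,y_1]\cdots[x_g,y_g]=\gamma$ in $G(\cO_r)$ satisfies
\[
\left|\frac{n(\gamma)}{|G(\cO_r)|^{2g-1}}-1\right|\leq Cq^{-\ell},
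\]
where $C$ is an absolute constant.
\item For every prime $p$, all jet schemes of $\Hom(\pi_g,G)$ over $\bar\F_p$ are irreducible.
\end{enumerate}
\end{cor}

\begin{proof}
By the Frobenius formula, the left-hand side in (1) is at most $\zeta_{G(\cO)}(2g-2)-1$. So (1) follows from Theorem~\ref{thm:unramified}.

Let $X$ be the scheme of $(r-1)$-jets of $\Hom(\pi_g,G)$ over $\F_p$, and put $e=(2g-1)r\dim G$. Since $X$ is a fibre of a morphism between smooth varieties whose dimensions differ by $e$, each of its components has dimension at least $e$. By (1) for $\cO=\F_q[[t]]$, we have $|X(\F_q)|/q^e\to1$ as $q$ runs through the powers of $p$. The Lang--Weil estimates now show that $X$ has exactly one geometric component.
\end{proof}

If $p$ is not special for $G$, the same proof, using Theorem~\ref{thm:unramified}(2), gives the irreducibility of the jet schemes for all $g\geq3$.

\end{document}
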